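\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\S{\mathbb S}
\def\p{\partial}
\def\g{\gamma}
\def\l{\lambda}
\def\o{\omega}
\def\G{\mathcal G}
\def\D{\mathcal D}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{The lens rigidity problem for asymptotically conic metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study lens rigidity for asymptotically conic metrics in dimension $n\geq3$. We prove that the lens data at infinity, together with finitely many Taylor coefficients, determine the metric near infinity. If there is a strictly convex exhaustion function, they determine it globally up to isometry. This covers short range perturbations of asymptotically Euclidean metrics, and conjugate points are allowed. The main step is the ellipticity of a conjugated ray transform acting on the linearized curvature. We verify it one direction at a time, following Zhou's treatment of general flows.
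\end{abstract}
\maketitle

\section{Introduction}

Let $Y$ be a closed manifold of dimension $n-1\geq2$. A metric on $(r_0,\infty)\times Y$ is \emph{asymptotically conic} if
\begin{equation}\label{conic}
g=dr^2+r^2k_r,
\end{equation}
where $k_r$ is a family of metrics on $Y$ that is smooth in $1/r$ up to $1/r=0$. The limit $k_\infty$ is the \emph{link}. These are the scattering metrics of Melrose \cite{Mel} in normal form. When the link is the unit sphere, $g$ is \emph{asymptotically Euclidean}.

Write the momentum of a unit speed geodesic $\g(t)=(r(t),y(t))$ as $\dot r\,dr+p$, with $p\in T_y^*Y$. If $r\to\infty$ as $t\to-\infty$, then $(y,p)$ has a limit $(y_-,p_-)$. Each point of $T^*Y$ is the limit for exactly one geodesic, up to a shift of time. Suppose that $\g$ also escapes as $t\to+\infty$, as it does whenever $|p_-|$ is large. Then it has an outgoing limit $(y_+,p_+)$ and a renormalized length
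$$\ell=\lim_{R\to\infty}\big(\mathrm{length}(\g\cap\{r\leq R\})-2R\big).$$
Following Guillarmou, Lassas and Tzou \cite{GLT}, we call the map
$$(y_-,p_-)\mapsto(y_+,p_+,\ell)$$
the \emph{lens data} of $g$. On $\R^n$ these are the classical scattering data: direction, impact parameter and time delay. The lens rigidity problem of \cite{GLT} is the following.

\emph{Is an asymptotically conic metric determined by its lens data?}

For a compact manifold, the known approach starts at a strictly convex boundary and removes one layer at a time. Here there is no outermost layer. Even if the whole Taylor series at infinity has been found, an unknown rapidly decreasing remainder is present along every geodesic. Our main theorem recovers this remainder.

\begin{Theorem}\label{main}
For every metric $k_\infty$ on $Y$ there is an integer $N$ with the following property. Let $g=dr^2+r^2k_r$ and $\tilde g=dr^2+r^2\tilde k_r$ be asymptotically conic with link $k_\infty$, and let $\tilde k_r-k_r=O(r^{-N})$. If their lens data agree for all sufficiently large $|p_-|$, then $g=\tilde g$ for all sufficiently large $r$.

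One may take $N=2$ if $k_\infty$ has constant curvature $1$. One may take $N=1$, so that only the link is assumed known, if the time $2\pi$ map of the geodesic flow of $k_\infty$ has a dense orbit in the unit sphere bundle. This is the case if $Y$ is connected and negatively curved.
\end{Theorem}

The theorem has no hypothesis on conjugate points, analyticity or the interior of the manifold. Some prior information at infinity is necessary. If all geodesics of the link have period $\pi$, then the lens data of the exact cone are $(y_+,p_+,\ell)=(y_-,p_-,0)$. So the cones over non-isometric Zoll spheres of period $\pi$ \cite{Be} cannot be distinguished.

Once the metric is known near infinity, the compact theory applies, and we obtain a global result.

\begin{Corollary}\label{global}
Let $g,\tilde g$ be complete metrics on a connected manifold $X$ of dimension $n\geq3$. Assume that outside a compact set they are asymptotically conic with the same link, and that $\tilde k_r-k_r=O(r^{-N})$ with $N$ as in Theorem \ref{main}. Assume also that $g$ admits a smooth strictly convex exhaustion function. If $g$ and $\tilde g$ have the same lens data, then $g=\Psi^*\tilde g$ for a diffeomorphism $\Psi$ equal to the identity near infinity.
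\end{Corollary}

Such a function exists if $(X,g)$ is a Cartan--Hadamard manifold, or if it has positive sectional curvature \cite{GW}. No such condition is placed on $\tilde g$. We do not treat $n=2$, and for a general link we do not decide which of the first $N$ Taylor coefficients are determined by the data.

For compact manifolds of dimension at least three, Uhlmann and Vasy \cite{UV} inverted the geodesic ray transform near a strictly convex boundary point, and Zhou \cite{Zh} extended this to general flows. Stefanov, Uhlmann and Vasy \cite{SUV} then proved lens rigidity in the presence of a strictly convex function. The recent scattering results \cite{Ji,Ni} apply that theorem on a compact set outside which the metric is known.

Less is known when the unknown part of the metric reaches infinity. Joshi and S\'a Barreto \cite{JS} studied the recovery of the Taylor series from the scattering matrix. The paper \cite{GLT} proves injectivity of the ray transform under non-trapping and no conjugate point assumptions. It also has results on the Taylor series and on deformations, under hypotheses on the link and the curvature. Our treatment of the two special classes of links in Theorem \ref{main} is of the same kind. The closest earlier works are those of Vasy and Zachos \cite{VZ} for functions and of Jia and Vasy \cite{JV} for tensors. They invert the \emph{linear} transform near infinity, for Gaussian decay and for links with no conjugate points within distance $\pi/2$. To our knowledge the nonlinear problem has remained open, even for asymptotically Euclidean metrics with the same Taylor series. On the linear level, Proposition \ref{weighted} below gives injectivity near infinity on all rapidly decreasing two-tensors in the normal gauge, for every link. This is an analog of Helgason's support theorem \cite{He}.

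Our proof rests on the idea of \cite{Zh}: compute the symbol of the exponentially conjugated operator in polar coordinates, so that each direction contributes its own one-dimensional Gaussian integral. The curves and the weight may then depend on the direction in an arbitrary way. We use this in the semiclassical setting introduced by Vasy \cite{Va}, for a weight that is far from invertible, and we recover the missing components by differentiating in the direction. The unknown is the linearized curvature, that is, the Saint-Venant operator \cite{Sh} applied to $\tilde g-g$. The metric and the connection are recovered from it by transport equations, a device familiar from unique continuation for Einstein metrics \cite{Bi,IK}. As in \cite{SU}, the nonlinearity is handled as a quadratic error by interpolation. An iteration in the semiclassical parameter then turns rapid decrease into vanishing.

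\section{Proof of the main theorem}

We begin with the geodesics near infinity. Put $x=\log r$, $\rho=1/r$, $q=\dot r$ and $ds=\rho^2dt$. With primes denoting $s$-derivatives and $|p|$ the $k_r$-norm, Hamilton's equations become
\begin{equation}\label{flow}
\rho'=-q,\quad q'=\tfrac12\p_\rho(\rho^2|p|^2),\quad y'=\tfrac12\p_p|p|^2,\quad p'=-\tfrac12\p_y|p|^2,
\end{equation}
on the hypersurface $q^2+\rho^2|p|^2=1$. This flow is smooth up to $\rho=0$ and transversal to it. Together with $|q|=1+O(\rho^2)$, this justifies the definition of the lens data. The direction of $(\rho',y')$ is a local coordinate on the fibers of the hypersurface, also at $\rho=0$. So in the variables $(\rho,y)$ the geodesics form a general family of curves as in \cite{FSU,Zh}. We extend $k$ smoothly to small negative $\rho$ when convenient.

\emph{Dilation by $R$} replaces $g$ by $dr^2+r^2k_{Rr}$ and divides $p$ and $\ell$ by $R$. As $R\to\infty$, the dilated system \eqref{flow} converges smoothly on $\{0\leq\rho\leq2\}$ to that of the cone over $k_\infty$. The geodesics of the cone with $\min r=1$ are given by
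\begin{equation}\label{cone}
\rho=\sin s,\quad 0<s<\pi,\qquad y(s)\ \text{a unit speed geodesic of } k_\infty .
\end{equation}
Hence a geodesic of $g$ tangent to a level set $\{x=x_c\}$, with $x_c$ large, is a small perturbation of \eqref{cone} after dilation by $e^{x_c}$. In particular $x$ has a nondegenerate strict global minimum at the point of tangency. Let $\G$ be the manifold of these geodesics. We parameterize it by the point of tangency $(x_c,y_c)$ and the direction $\o_c$ there.

A symmetric two-tensor $f$ is \emph{tangential} if $f(\p_r,\cdot)=0$. Then $f=r^2\varphi$, where $\varphi=\varphi_r$ is a family of tensors on $Y$. For $\g\in\G$ we set
\begin{equation}\label{ray}
If(\g)=\int f(\dot\g,\dot\g)\,dt,\qquad \hat If(\g)=e^{-x_c}If(\g)=\int\varphi(y',y')\,ds,
\end{equation}
where the last integral is computed after dilation by $e^{x_c}$.

\begin{Lemma}\label{quadratic}
Suppose $g,\tilde g$ have the same link, and the same lens data for large $|p_-|$. Let $f=\tilde g-g=r^2\varphi$. For $\g\in\G$ with $x_c$ large, let $\varepsilon$ be the $C^1$ norm of $(\rho,y)\mapsto\varphi_{e^{x_c}/\rho}(y)$ on $[0,1]\times Y$. Then $|\hat If(\g)|\leq C\varepsilon^2$.
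\end{Lemma}

\begin{proof}
Dilate by $e^{x_c}$. For $0\leq\sigma\leq1$ let $\g_\sigma$ be the geodesic of $g+\sigma f$ with the same incoming limit as $\g$. Along $\g$ the vector field \eqref{flow} changes by $O(\varepsilon)$. By Gronwall's inequality on a bounded $s$-interval, the lift of $\g_\sigma$ is $O(\varepsilon)$-close to that of $\g$. The second derivatives of $\varphi$ are bounded, so $\varphi$ and its first derivatives are $O(\varepsilon)$ along $\g_\sigma$ as well. Therefore the $\sigma$-derivatives of the lifted curve and of its outgoing limit are $O(\varepsilon)$. It follows that
$$\int f(\dot\g_\sigma,\dot\g_\sigma)\,dt=If(\g)+O(\varepsilon^2).$$
Apply the first variation formula to the length of $\g_\sigma\cap\{r\leq R\}$, integrate in $\sigma$, and let $R\to\infty$. This gives
$$\ell(1)-\ell(0)=\int_0^1p_+\cdot\p_\sigma y_+\,d\sigma+\frac12\int_0^1\!\!\int f(\dot\g_\sigma,\dot\g_\sigma)\,dt\,d\sigma .$$
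The left side is zero. The curve $\sigma\mapsto(y_+,p_+)$ is closed and has length $O(\varepsilon)$, so the first term on the right is $O(\varepsilon^2)$.
\end{proof}

We next prove a local estimate in the setting of general flows. Let $z=(x,y)\in\R\times\R^{n-1}$. Let $\g_{z,\l,\o}(t)$ be a smooth family of curves, defined for small $z,\l,t$ and for $\o\in\S^{n-2}$, with
$$\g_{z,\l,\o}(0)=z,\qquad \dot\g_{z,\l,\o}(0)=(\l,\o),\qquad \frac{d^2}{dt^2}(x\circ\g_{0,0,\o})(0)>0 .$$
Let $w(z,\l,\o,t)$ be a smooth matrix weight acting on vectors $F=(F',F'')$. We assume it is supported in $|t|\leq t_0$, where $t_0$ is small depending on the curves. Let $W(\l,\o)$ be the restriction of $w(0,\l,\o,0)$ to the vectors with $F''=0$.

Given a unit vector $\hat\eta\in\R^{n-1}$, put $\nu=\hat\eta\cdot\o$. Let $\p_\nu$ be the vector field on $\S^{n-2}\setminus\{\pm\hat\eta\}$ that is tangent to the meridians and satisfies $\p_\nu\nu=1$. In place of the invertibility of $W$ we assume the following.

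\begin{itemize}
\item[(N)] For every $\hat\eta$, every $(b_1,b_2)\in\C^2\setminus0$ and every complex $F'\neq0$, there is $j\geq0$ such that $(b_1\p_\l+b_2\p_\nu)^jWF'$ does not vanish identically on $\{\l=\nu=0\}$.
\end{itemize}

Fix a cutoff $\vartheta(z)$ with sufficiently small support, equal to $1$ near $0$. For $\chi\in C_c^\infty(-1,1)$, $\psi\in C^\infty(\S^{n-2})$ and small $h>0$, define
\begin{equation}\label{A}
AU(z)=h^{-1}\vartheta(z)e^{x/h}\iiint\chi(\l/\sqrt h)\,\psi(\o)\,w\,(e^{-x/h}U)(\g_{z,\l,\o}(t))\,dt\,d\l\,d\o .
\end{equation}

\begin{Proposition}\label{local}
Assume \textup{(N)}. There are finitely many operators $A_i$ of the form \eqref{A}, a ball $B$ about $0$, and constants $C,K$, such that for small $h$ and $U=(U',U'')\in C_c^\infty(\R^n)$,
$$\|U\|_{L^2(B)}\leq C\|U''\|_{L^2}+C\sqrt h\,\|U\|_{L^2}+Ch^{-K}\sum_i\|A_iU\|_{H^1}.$$
The same cutoffs, ball and constants serve for all curves and weights that are sufficiently close in $C^\infty$ to the given ones.
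\end{Proposition}

\begin{proof}
Write $\zeta=(\xi,\eta)$, $\mu=\xi+i$, and $\Op(b)=b(z,hD_x,\sqrt hD_y)$. We call a symbol \emph{bounded} if it and all its derivatives are bounded uniformly in $h$. If $b$ has fixed compact support in $z$, its Fourier expansion in $z$ shows that
\begin{equation}\label{L2}
\|\Op(b)\|_{L^2\to L^2}\leq C\max_{|\beta|\leq n+1}\sup|\p_z^\beta b| .
\end{equation}

\emph{The symbol.} Introduce polar coordinates $(\tau,\theta)\in\R\times\S^{n-2}$ by
$$\g_{z,\l,\o}(t)-z=\big(\l\tau+\alpha(z,\tau,\l,\theta)\tau^2,\ \tau\theta\big).$$
Here $\tau=t+O(t^2)$ and $\theta=\o+O(t)$. On the support of the integrand we have $\alpha\geq\alpha_0>0$ and $|\tau\p_\l\alpha|\leq1/2$. With $\tau=\sqrt h\,T$ and $\l=\sqrt h\,\Lambda$ we find $A=\Op(\sigma)$, where
\begin{equation}\label{symbol}
\begin{gathered}
\sigma=\iiint\chi(\Lambda)\,v(z,\sqrt h\,T,\sqrt h\,\Lambda,\theta)\,e^{i\Phi}\,dT\,d\Lambda\,d\theta,\\
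\Phi=T(\mu\Lambda'+\eta\cdot\theta),\qquad \Lambda'=\Lambda+T\alpha .
\end{gathered}
\end{equation}
The amplitude $v$ is smooth, and $v(z,0,\l,\theta)=\vartheta(z)\psi(\theta)w(z,\l,\theta,0)$.

Use $\Lambda'$ as a variable in place of $\Lambda$, and set $G=\chi v\,e^{-T\Lambda'}/\p_\Lambda\Lambda'$. On its support, $T\Lambda'\geq\alpha_0T^2-|T|$ and $|\Lambda'|\leq C\langle T\rangle$. So $G$ and its derivatives in $z,\theta,\sqrt h$ are uniformly Schwartz in $(T,\Lambda')$. With $\hat G(z,s,\Lambda',\theta)=\int Ge^{isT}dT$, we have
\begin{equation}\label{hat}
\sigma=\iint\hat G(z,\xi\Lambda'+\eta\cdot\theta,\Lambda',\theta)\,d\Lambda'\,d\theta .
\end{equation}
Derivatives of $\sigma$ are integrals of the same type. For $|\xi|\geq1$, substitute $s=\xi\Lambda'+\eta\cdot\theta$ for $\Lambda'$. It follows that $|\mu|\sigma$ is a bounded symbol, that it is uniformly Lipschitz in $\sqrt h$, and that
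\begin{equation}\label{largexi}
|\xi|\sigma=2\pi\int G(z,0,-\eta\cdot\theta/\xi,\theta)\,d\theta+O(|\xi|^{-1}).
\end{equation}

\emph{The region where $|\eta|/|\mu|$ is large.} Fix $\chi_0\in C_c^\infty(-1,1)$ with integral $1$. Let $\psi$ be supported within distance $1/10$ of a point $\theta_\psi$, and let $\sigma_j$ be the symbol for $\chi=\chi_0^{(j)}$. Put $\hat\eta=\eta/|\eta|$ and $\nu=\hat\eta\cdot\theta$. For a large constant $R_0$ we work in
$$\Gamma=\{|\eta|>R_0|\mu|,\ |\hat\eta\cdot\theta_\psi|<1/5\}.$$
There $|\nu|\leq1/2$ on the support of $v$, since $t_0$ is small.

Insert a cutoff in $T$ that is supported in $|T|<1$ and equals $1$ for $|T|\leq1/2$. The error is $O(|\eta|^{-\infty})$ with all derivatives, by integration by parts with $\p_\nu$ in the variables $(T,\Lambda',\theta)$. For $|T|\leq1$, in the variables $(T,\Lambda,\theta)$, we have
$$\p_\Lambda\Phi=\varkappa\,\p_\nu\Phi,\qquad \varkappa=\frac{\mu(1+\sqrt h\,T\p_\l\alpha)}{|\eta|+\mu T\p_\nu\alpha}.$$
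Integrating by parts in $\Lambda$ and then in $\theta$ gives, for any such cut off amplitude $v$,
$$\int\chi'(\Lambda)\,v\,e^{i\Phi}=-\int\chi(\Lambda)\,(Lv)\,e^{i\Phi},\qquad Lv=\sqrt h\,\p_\l v-\dv(\varkappa v\,\p_\nu).$$
Let $\delta=(h+|\mu|^2/|\eta|^2)^{1/2}$. The coefficients of $\delta^{-1}L$ are bounded, together with all their derivatives in $z,T,\l,\theta,\zeta$. At $T=0$ this operator equals
$$L_0=b_1\p_\l+b_2(\p_\nu+\dv\p_\nu),\qquad (b_1,b_2)=\delta^{-1}(\sqrt h,-\mu/|\eta|),$$
and $(b_1,b_2)$ is a unit vector in $\C^2$.

Apply the identity $j$ times and return to the form \eqref{hat}. This time substitute $s=\xi\Lambda'+|\eta|\nu$ for $\nu$. We see that $|\eta|\delta^{-j}\sigma_j$ is bounded on $\Gamma$ with all derivatives. The amplitude is now evaluated at $\nu=(s-\xi\Lambda')/|\eta|$, and replacing this by $\nu=0$ costs $O(|\mu|/|\eta|)$. The integral in $s$ then gives $2\pi$ times the value at $T=0$. Thus at $z=0$,
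\begin{equation}\label{largeeta}
|\eta|\delta^{-j}\sigma_j=2\pi(-1)^j\int_{\nu=0}L_0^j\big(\psi\,w(0,\l,\theta,0)\big)\big|_{\l=0}\,d\theta+O\big(|\mu|/|\eta|+\sqrt h\big).
\end{equation}
The constant in the error does not depend on $R_0$, once $R_0$ is large.

Given $\hat\eta$, $(b_1,b_2)$ and $F'\neq0$, take the least $j$ in (N). On $\{\l=\nu=0\}$ we then have
$$L_0^j(\psi WF')=\psi\,(b_1\p_\l+b_2\p_\nu)^jWF' .$$
So the leading term of \eqref{largeeta} does not annihilate $F'$, for a suitable $\psi$ concentrated near a point $\theta_\psi$ of the equator $\nu=0$. The set of unit vectors $\hat\eta,(b_1,b_2),F'$ is compact. Hence finitely many pairs $(\psi,j)$ give leading terms that are jointly bounded below on $F'$, where for each $\hat\eta$ we use only those $\psi$ with $|\hat\eta\cdot\theta_\psi|\leq1/10$. Now fix $R_0$ so large, and take $h$ so small, that the errors do not affect this bound.

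To each of these operators $A_i$ we attach the multiplier $e_i=|\eta|\delta^{-j}e_i^0$. Here $e_i^0$ is smooth and homogeneous of degree $0$ in $(\xi,1,\eta)$. It is supported in a closed subcone of $\Gamma$, and it equals $1$ where $|\eta|\geq2R_0|\mu|$ and $|\hat\eta\cdot\theta_\psi|\leq1/10$.

\emph{The region $|\eta|\leq2R_0|\mu|$.} It suffices to consider $z=0$ and $h=0$, where $\alpha=\alpha(\theta)$. For each direction $\theta$ the integral in $T$ in \eqref{symbol} is Gaussian, as in \cite{Zh}. On $F'$ we get
$$\sigma=\iint\chi(\Lambda)\psi(\theta)W(0,\theta)\Big(\frac{\pi}{-i\mu\alpha(\theta)}\Big)^{1/2}\exp\Big(\frac{-i(\mu\Lambda+\eta\cdot\theta)^2}{4\mu\alpha(\theta)}\Big)\,d\Lambda\,d\theta .$$
The scalar factor never vanishes. So if $\sigma F'=0$ for all $\chi$ and $\psi$, then $W(0,\cdot)F'\equiv0$. By (N) with $b_1=0$, this forces $F'=0$.

Compactify the region by adding points where $\xi=\pm\infty$ and $\eta/\xi$ has a limit $\eta_\infty$. By \eqref{largexi}, $|\mu|\sigma$ extends continuously, with value
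$$2\pi\int\chi(-\eta_\infty\cdot\theta)\psi(\theta)W(0,\theta)\,d\theta .$$
If this annihilates $F'$ for all $\chi$ and $\psi$, then $W(0,\theta)F'=0$ whenever $|\eta_\infty\cdot\theta|<1$. Again (N) gives $F'=0$. By compactness, finitely many pairs $(\chi,\psi)$ give a lower bound on the whole region. To these operators $A_i$ we attach $e_i=|\mu|$.

\emph{The parametrix.} Let $\sigma_i$ now denote the symbol of $A_i$. We claim that
\begin{equation}\label{temperate}
|e_i(\zeta+\zeta')-e_i(\zeta)|\,|\p_z^\beta\sigma_i(z,\zeta)|\leq C_\beta|\zeta'|\langle\zeta'\rangle^{K}.
\end{equation}
This is clear for $e_i=|\mu|$. For the other multipliers, put $\bar e=\langle\eta\rangle(h+|\mu|^2/\langle\eta\rangle^2)^{-j/2}$. Then $|e_i|+|\nabla e_i|\leq C\bar e$ and $\bar e(\zeta+\zeta')\leq C\bar e(\zeta)\langle\zeta'\rangle^K$. This proves the claim for $\zeta\in\Gamma$, where $\bar e\,\p_z^\beta\sigma_i=O(1)$. If $\zeta\notin\Gamma$, the left side vanishes unless $|\zeta'|\geq c\langle\zeta\rangle$, and then the polynomial growth of $e_i$ suffices.

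Stack the symbols $e_i\sigma_i$ and the projection $F\mapsto\vartheta F''$ into one matrix symbol $b$. It is bounded, and we have shown that $|b(0,\zeta)F|\geq c|F|$. The same holds for $z$ near $0$. So $E=\vartheta_1(b^*b)^{-1}b^*$ is a bounded symbol, if $\vartheta_1(z)$ is a cutoff with small support. Let $B$ be a ball on which $\vartheta_1=1$, and let $E_i,E''$ be the blocks of $E$.

For any symbol $e$, the symbol of $\Op(e)\Op(\sigma_i)$ is
$$(2\pi)^{-n}\int e^{iz\cdot\upsilon}\,e\big(z,\zeta+(h\upsilon_x,\sqrt h\,\upsilon_y)\big)\,\mathcal F_z\sigma_i(\upsilon,\zeta)\,d\upsilon .$$
Take $e=E_ie_i$. By \eqref{temperate}, this differs from $E_ie_i\sigma_i$ by $O(\sqrt h)$, together with all $z$-derivatives. The block $E''$ is treated in the same way. By \eqref{L2},
$$\sum_i\Op(E_ie_i)A_iU+\Op(E'')(\vartheta U'')=\vartheta_1U+O_{L^2}\big(\sqrt h\,\|U\|_{L^2}\big).$$
Since $\delta\geq\sqrt h$, we have $|e_i|\leq Ch^{-K}\langle\zeta\rangle$. So $\Op(E_ie_i)$ maps $H^1$ to $L^2$ with norm $O(h^{-K})$, and the estimate follows.

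All upper bounds above involve only finitely many derivatives of the curves and the weight. The leading terms depend continuously on these data, uniformly on the two compact parameter sets. This proves the last assertion.
\end{proof}

We return to the metric \eqref{conic}. The weight of $I$ itself does not satisfy (N) on two-tensors, because of the gauge invariance. We therefore pass to the linearized curvature.

Let $\nabla$ be the Levi-Civita connection of $g$. We have $\nabla_{\p_r}\p_r=0$ and $|\nabla\p_r|\leq C/r$, and the curvature satisfies $|\mathrm{Rm}|\leq C/r^2$. Let $f$ be tangential and suppose that, for some large $m$,
\begin{equation}\label{decay}
|\nabla^jf|_g\leq C_jr^{-m-j},\qquad j\geq0 .
\end{equation}
Define a two-form $a$ by integrating the equation
$$(\nabla_{\p_r}a)(P,Q)=f(Q,\nabla_P\p_r)-f(P,\nabla_Q\p_r)$$
from infinity. It is tangential and satisfies \eqref{decay}. Put $u=f-a$ and
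\begin{align*}
\Omega(Z;P,Q)&=(\nabla_Pf)(Q,Z)-(\nabla_Qf)(P,Z)+(\nabla_Za)(P,Q),\\
S(P,Q,Z,Z')&=f_{PZ}(Q,Z')+f_{QZ'}(P,Z)-f_{PZ'}(Q,Z)-f_{QZ}(P,Z'),
\end{align*}
where $f_{PZ}$ is the symmetrized second covariant derivative of $f$. The tensor $S$ has the symmetries of a curvature tensor. By the choice of $a$, we have $u(\p_r,\cdot)=0$ and $\Omega(\p_r;\cdot,\cdot)=0$. Direct substitution gives
\begin{align}
(\nabla_Pu)(Q,Z)-(\nabla_Qu)(P,Z)&=\Omega(Q;P,Z)-\Omega(P;Q,Z),\label{S1}\\
(\nabla_P\Omega)(Q;Z,Z')-(\nabla_Q\Omega)(P;Z,Z')&=S(P,Q,Z,Z')+\mathrm{Rm}*u,\label{S2}
\end{align}
where $*$ denotes a sum of contractions. Our unknown is
$$F=(F',F''),\qquad F'=r^2S,\qquad F''=(u,r\Omega).$$
Its components in orthonormal frames are invariant under dilation. From now on, $L^2$ norms are taken with respect to $dx\,dy$.

\begin{Lemma}\label{curvature}
\textup{(a)} If $1/h<m$ and $x_1$ is large, then
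$$\|e^{x/h}F''\|_{L^2(x\geq x_1)}\leq Ch\,\|e^{x/h}F\|_{L^2(x\geq x_1)} .$$
\textup{(b)} Let $\g_\sigma$ be a smooth family in $\G$, with $t=0$ at the points of tangency. Let $V$ be its velocity and $J$ its variation field. Then
\begin{equation}\label{second}
\p_\sigma^2If(\g_\sigma)=\int\big(S(J,V,J,V)+w''F''\big)\,dt .
\end{equation}
The weight $w''$ is polynomial in $1/r$, $\mathrm{Rm}$, $V$, $J$ and covariant derivatives of $J$ in $t$ and $\sigma$.
\end{Lemma}

\begin{proof}
Take $P=\p_r$ in \eqref{S1} and \eqref{S2}. We have
$$(\nabla_Qu)(\p_r,Z)=-u(\nabla_Q\p_r,Z),\qquad (\nabla_Q\Omega)(\p_r;\cdot,\cdot)=-\Omega(\nabla_Q\p_r;\cdot,\cdot).$$
Hence $|r\nabla_{\p_r}F''|\leq C|F|$, and so $|F''(x,y)|\leq C\int_x^\infty|F(x',y)|\,dx'$. Young's inequality gives (a).

For (b), note that $If=\int u(V,V)\,dt$, and write $\dot J=\nabla_VJ$. By \eqref{S1},
$$(\nabla_Ju)(V,V)=(\nabla_Vu)(J,V)+\Omega(V;J,V).$$
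Since $\nabla_VV=0$, integration by parts gives
$$\p_\sigma If=\int\big(\Omega(V;J,V)+u(V,\dot J)\big)\,dt .$$
Differentiate again. The only terms containing derivatives of $F''$ are $(\nabla_J\Omega)(V;J,V)$ and $(\nabla_Ju)(V,\dot J)$. By \eqref{S1} and \eqref{S2}, their sum is
$$S(J,V,J,V)+(\nabla_V\Omega)(J;J,V)+(\nabla_Vu)(J,\dot J),$$
up to terms linear in $F''$. Integrate the last two terms by parts. There are no boundary terms, because the variation fields grow at most like a fixed power of $r$ and $m$ is large.
\end{proof}

We shall need two mapping properties to control the distant parts of the geodesics, where there may be conjugate points. Let $I_w$ be the ray transform with a compactly supported weight $w$ along the general family \eqref{flow}, and let $I_w^t$ be its transpose. Then
\begin{equation}\label{half}
I_w:L^2\to H^{1/2},\qquad I_w^t:H^{1/2}\to H^1,
\end{equation}
with norms at most $C\|w\|_{C^{j_0}}$ for some fixed $j_0$. To see this, use a partition of unity to reduce to weights supported on short arcs. Then $I_w^*I_w$ is a pseudodifferential operator of order $-1$, see \cite{FSU}. So $I_w:H^{-1/2}\to L^2$ and $I_w^t:L^2\to H^{1/2}$. Differentiation under the integral gives $I_w:H^{1/2}\to H^1$ and $I_w^t:H^1\to H^{3/2}$, and \eqref{half} follows by interpolation.

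Let $\D(x)$ be the supremum, over the geodesics with $x_c=x$, of the derivatives of $\hat If$ of order at most three in $(x_c,y_c,\o_c)$.

\begin{Proposition}\label{weighted}
For each sufficiently large $x_1$ there are $h_0,C,K>0$ with the following property. If $0<h\leq h_0$, and if $f$ is tangential and satisfies \eqref{decay} with some $m>1/h$, then
\begin{equation}\label{Carleman}
\|e^{x/h}F\|_{L^2(x\geq x_1)}\leq C\|e^{x/h}F\|_{L^2(x_1\leq x\leq x_1+1)}+Ch^{-K}\sup_{x\geq x_1}e^{x/h+x}\,\D(x).
\end{equation}
\end{Proposition}

\begin{proof}
Fix a point $(x^*,y^*)$ with $x^*\geq x_1+1$. Dilate by $e^{x^*}$ and choose coordinates $z=(x,y)$ centered at this point. Near it, the geodesics tangent to the level sets of $x$ are parameterized by $(x_c,y_c)\in\R^n$ and $\o_c\in\S^{n-2}$.

For $e\in\R^n$, let $D_e$ be the derivative in $(x_c,y_c)$ in the direction $e$, with $\o_c$ fixed. Its variation field $J_e$ is linear in $e$, and $J_e=e$ at the point of tangency. Let $e$ run through the sums of two coordinate vectors, equal or distinct. Then \eqref{second} expresses the vector $(D_e^2If)_e$ as a weighted ray transform of $F$.

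Measure $s$ from the point of tangency. Let $\kappa(s)$ be a cutoff with small support, equal to $1$ near $0$, and split the integral by means of $\kappa$ and $1-\kappa$:
\begin{equation}\label{split}
(D_e^2If)_e=I_{\rm near}F+I_{\rm far}F .
\end{equation}

We check (N) for $I_{\rm near}$. Up to a positive factor, $WF'$ consists of the numbers $S(J_e,V,J_e,V)$ with $V=(\l,\o)$. Suppose that all powers of $b_1\p_\l+b_2\p_\nu$ annihilate them on $\{\l=\nu=0\}$. The map $e\mapsto J_e$ is invertible for small $\l$. So by polarization and Leibniz's rule, the same is true of the quadratic form $S(\cdot,V,\cdot,V)$. This form is analytic in $(\l,\nu)$. It therefore vanishes at
$$V=\Big(b_1\varsigma,\ b_2\varsigma\,\hat\eta+\sqrt{1-b_2^2\varsigma^2}\;\o'\Big)$$
for all small $\varsigma\in\C$ and all real unit vectors $\o'\perp\hat\eta$. The multiples of these vectors are Zariski dense in the complex hyperplane $\{b_2\l=b_1\hat\eta\cdot\o\}$, since $n\geq3$. Every complex two-plane contains a nonzero vector of this hyperplane. Hence $S(P,Q,P,Q)=0$ for all $P,Q$, and so $S=0$.

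Thus Proposition \ref{local} applies. The dilated metrics converge to the cone and $Y$ is compact, so the constants and the size of $B$ can be taken independent of $(x^*,y^*)$. There is $c>0$ such that $x\geq x_c+3c$ on the support of $1-\kappa$. We take $\vartheta$ supported in $|x|\leq c/2$, and we restrict to geodesics with $|x_c|<c$. Put $U=\vartheta_2e^{x/h}F$, where the cutoff $\vartheta_2$ is supported in $|x|\leq1$ and equals $1$ on the truncated curves through $\supp\vartheta$. By \eqref{split},
\begin{equation}\label{AU}
A_iU=h^{-1}\vartheta e^{x/h}\iint\chi_i(\l/\sqrt h)\psi_i(\o)\big((D_e^2If)_e-I_{\rm far}F\big)(\g_{z,\l,\o})\,d\l\,d\o .
\end{equation}

The geodesics occurring in \eqref{AU} have $x_c=x(z)+O(h)$. So the first term of \eqref{AU} has $H^1$ norm at most
$$Ch^{-K}\sup_{|x|\leq1}e^{x/h}\,\D(x^*+x).$$

For the second term, recall that \eqref{flow} is smooth and that $t=\int\rho^{-2}ds$. Each derivative in $(\g,s)$ of the weight of $I_{\rm far}$ is therefore bounded by a power of $r$. For a fixed large $m_0$, the product of this weight with $\rho^{m_0}$, extended by zero to $\rho<0$, is bounded in $C^{j_0}$. Apply the first part of \eqref{half} to $\rho^{-m_0}F$, and the second part to the integral in $(\l,\o)$. The second term of \eqref{AU} then has $H^1$ norm at most
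$$Ch^{-K}e^{c/h}\|e^{m_0x}F\|_{L^2(x\geq2c)}\leq Ch^{-K}e^{-c/(2h)}\|e^{-x}e^{x/h}F\|_{L^2(x\geq0)},$$
provided $1/h\geq4(m_0+1)$.

Undo the dilation. We have obtained
\begin{multline*}
\|e^{x/h}F\|_{L^2(B)}\leq C\big\|e^{-|x-x^*|}e^{x/h}\big(|F''|+\sqrt h\,|F|\big)\big\|_{L^2(x\geq x_1)}\\
+Ch^{-K}\sup_{|x-x^*|\leq1}e^{x/h}\,\D(x),
\end{multline*}
where $B$ is a ball of fixed size about $(x^*,y^*)$. Cover $\{x\geq x_1+1\}$ by such balls, with boundedly many in each slab of unit width, and sum the squares. By Lemma \ref{curvature}(a),
$$\|e^{x/h}F\|_{L^2(x\geq x_1+1)}\leq C\sqrt h\,\|e^{x/h}F\|_{L^2(x\geq x_1)}+Ch^{-K}\sup_{x\geq x_1}e^{x/h+x}\,\D(x).$$
The $L^2$ norms are finite because $m>1/h$. For small $h$ we can absorb the part of the first term on the right that lies over $x\geq x_1+1$. This gives \eqref{Carleman}.
\end{proof}

If $f$ is rapidly decreasing and $If=0$ on $\G$, then letting $h\to0$ in \eqref{Carleman} gives $f=0$ for $x>x_1+1$. This is the linear statement mentioned in the introduction.

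We now take $f=\tilde g-g=r^2\varphi$ as in Theorem \ref{main}, and first recover the Taylor series.

\begin{Lemma}\label{Taylor}
For a suitable $N=N(k_\infty)$, the hypotheses of Theorem \ref{main} imply $\varphi=O(r^{-\infty})$. One may take the values of $N$ stated in the theorem.
\end{Lemma}

\begin{proof}
Suppose $\varphi=r^{-m}b+O(r^{-m-1})$, where $m\geq N\geq1$ and $b$ is a symmetric tensor on $Y$. We must show $b=0$. In Lemma \ref{quadratic} we have $\varepsilon=O(e^{-mx_c})$. Multiply \eqref{ray} by $e^{mx_c}$ and let $x_c\to\infty$. By \eqref{cone},
\begin{equation}\label{indicial}
\int_0^\pi\sin^ms\;b(y'(s),y'(s))\,ds=0
\end{equation}
for every unit speed geodesic of $k_\infty$. In other words, the tensor $f_0=r^{2-m}b$ on the exact cone has $If_0=0$ on $\G$.

Let $h_0$ be the constant of Proposition \ref{weighted} for the exact cone, and take $N>1/h_0$. For $f_0$ we have $|F(x,y)|=e^{-mx}|F(0,y)|$ and $\D=0$. Let $1/h$ increase to $m$ in \eqref{Carleman}. The right side stays bounded, while the left side tends to infinity unless $F=0$. Hence $b=0$.

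Suppose next that $k_\infty$ has constant curvature $1$ and $m\geq2$. After lifting to the sphere, $f_0$ is a tensor on $\R^n\setminus0$ whose integrals vanish along all lines that miss the origin. Let $\Pi$ be an affine two-plane that misses the origin, with orthonormal basis $P,Q$. Differentiating twice under parallel translation of lines in $\Pi$, we see that the function $S(P,Q,P,Q)$ has zero integral over every line in $\Pi$. It is $O(r^{-m-2})$, hence integrable on $\Pi$, so it vanishes. By continuity $S=0$. For a unit vector $P$ tangent to the sphere of radius one, a computation gives
$$S(\p_r,P,\p_r,P)=m(m-1)\,b(P,P).$$
Thus $b=0$.

Finally let $m\geq1$, and let $\phi_s$ be the geodesic flow of $k_\infty$. Regard $b$ as a function on the unit sphere bundle. The operator $\prod_{j=0}^m(\p_s-i(m-2j))$ maps $1_{[0,\pi]}\sin^ms$ to $m!\,(\delta_0-(-1)^m\delta_\pi)$. Since \eqref{indicial} holds for all translates of a geodesic, it follows that $b\circ\phi_\pi=(-1)^mb$. If $\phi_{2\pi}$ has a dense orbit, then $b$ is constant, and the constant is zero by \eqref{indicial}. In negative curvature the geodesic flow is mixing, so this case applies.
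\end{proof}

It remains to pass from rapid decrease to vanishing. By Lemma \ref{Taylor}, $\varphi$ and $F$ are $O(e^{-jx})$ for every $j$, together with all derivatives in $(x,y)$. Take $x_1$ large enough for Lemma \ref{quadratic} and Proposition \ref{weighted}, and put
$$M(x)=\|F\|_{L^2([x,\infty)\times Y)} .$$
The symmetric part of $u$ is $f$, so $M(x)$ controls the $L^2$ norm of $\varphi$ on $[x,\infty)\times Y$. Interpolate between this and the bounds on all weighted derivatives of $\varphi$. For every $\epsilon>0$, the quantity $\varepsilon$ of Lemma \ref{quadratic} is then at most $C_\epsilon M(x_c)^{1-\epsilon}$. Since $M$ is nonincreasing,
$$|\hat If|\leq C_\epsilon M(x)^{2-2\epsilon}\qquad\text{on }\{x_c\geq x\}.$$
All derivatives of $\hat If$ are bounded on $\G$. A second interpolation, on $\{x_c\geq x\}$, gives $\D(x)\leq CM(x)^{7/4}$. Since $M(x)\leq Ce^{-4x}$, we conclude that
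\begin{equation}\label{data}
e^x\,\D(x)\leq CM(x)^{3/2},\qquad x\geq x_1 .
\end{equation}

Fix $K$ as in \eqref{Carleman}. Put $Q_h=\|e^{x/h}F\|_{L^2(x\geq x_1)}$, which is finite. Then $e^{x/h}M(x)\leq Q_h$ for $x\geq x_1$. Let $x_h$ be the least $x\geq x_1+1$ such that $M(x)\leq h^{2K+2}$. Insert \eqref{data} into \eqref{Carleman}, and split the supremum at $x_h$. For $x\leq x_h$ we use that $M$ is bounded, and for $x\geq x_h$ that $M^{1/2}\leq h^{K+1}$. This gives
$$Q_h\leq Ch^{-K}e^{x_h/h}+ChQ_h .$$
For small $h$ the last term is absorbed. Therefore
$$M(x)\leq Ch^{-K}e^{-(x-x_h)/h},\qquad x\geq x_1,$$
with $C$ independent of $h$. By the definition of $x_{h/2}$, it follows that
$$x_{h/2}\leq x_h+Ch\log(1/h).$$
These increments are summable along $h=2^{-j}$. So $x_{2^{-j}}\leq x_\infty$ for some finite $x_\infty$ and all large $j$. Then $M(x_\infty)\leq2^{-j(2K+2)}$ for all large $j$, that is, $M(x_\infty)=0$. Hence $g=\tilde g$ for $r\geq e^{x_\infty}$, and Theorem \ref{main} is proved.

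For Corollary \ref{global} we use the following theorem of \cite[Section 8]{SUV}. Let $(X_0,g)$ be compact, of dimension at least three, with a smooth strictly convex function whose zero set is $\p X_0$. Let $\tilde g$ be a second metric, and suppose that $\p X_0$ is strictly convex for both. If the two metrics have the same lens relation on $X_0$, including lengths, then $g=\Psi^*\tilde g$ for a diffeomorphism $\Psi$ fixing $\p X_0$ pointwise.

Take for $X_0$ a sublevel set of the strictly convex exhaustion function. By Theorem \ref{main}, we may choose it so large that $g=\tilde g$ on a neighborhood of $\overline{X\setminus X_0}$. By convexity, every $g$-geodesic entering $X_0$ comes from infinity, leaves $X_0$ after a finite time, and escapes without returning. The $\tilde g$-geodesic with the same incoming limit coincides with it up to the entry point. It has the same outgoing limit, so it also coincides with it beyond the exit point. The renormalized lengths agree, and so the lengths inside $X_0$ agree. Thus the lens relations on $X_0$ are equal, and the quoted theorem gives $\Psi$. This isometry fixes $\p X_0$, and the two metrics agree near $\p X_0$. Hence $\Psi$ is the identity near $\p X_0$, and it extends by the identity to all of $X$. This proves Corollary \ref{global}.

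\end{document}
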